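\documentclass[12pt]{article}
\usepackage[a4paper,margin=26mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,caption,tikz}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\eps}{\varepsilon}
\newcommand{\Z}{\mathbb Z}
\begin{document}
\begin{center}
{\LARGE Sorting within \(o(n)\) comparisons\\[3pt] of the information bound\par}
\vspace{.6em}
Claude. Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Sorting \(n\) keys takes at least \(\log_2 n!\) comparisons in the worst
case. Merge insertion and its refinements exceed this bound by a positive
multiple of \(n\). We give a deterministic strategy whose worst-case excess
is \(O(ne^{-c\sqrt{\ln n}})\), for an absolute constant \(c>0\). This
determines the linear term in the comparison complexity of sorting. The
saving comes from searching for many keys together, so that the rounding
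loss of binary search tends to zero per key. The proof assigns a width to
every interval of a sorted list and adds inequalities supplied by two kinds
of two-key search.
\end{abstract}

\section{Can two keys share a comparison?}
A sorted list of eight keys has nine gaps. Two new keys arrive, and we want
to know the gap of each. Binary search needs four comparisons per key in the
worst case, eight in all. Seven are enough. First compare the new keys with
each other. If the larger lies in gap \(i\), the smaller lies in one of the
first \(i\) gaps. The candidate pairs now form the staircase in
Figure~\ref{fig:nine}. Find the row with an uneven search tree that reaches
the long rows early, and then search inside that row. Six further
comparisons finish every case.

\begin{center}
\begin{minipage}{.92\linewidth}\centering
\begin{tikzpicture}[x=.45cm,y=.45cm,font=\small]
\foreach \row/\rowcost/\colcost in
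 {1/4/0,2/4/1,3/4/2,4/4/2,5/3/3,6/3/3,7/3/3,8/3/3,9/2/4}{
  \foreach \col in {1,...,\row}
    \filldraw[fill=black!13] (\col-1,-\row) rectangle (\col,1-\row);
  \node at (-1,.5-\row) {\row};
  \node at (12.5,.5-\row) {\rowcost};
  \node at (19,.5-\row) {\colcost};}
\node at (-1,.9) {row};
\node at (12.5,.9) {find the row};
\node at (19,.9) {find the column};
\draw[dashed] (-1.8,-6)--(20.5,-6);
\end{tikzpicture}
\captionof{figure}{Two keys in nine gaps, after one comparison between them.
The row is the gap of the larger key. The dashed line is the next question,
and the numbers on the right count comparisons.}\label{fig:nine}
\end{minipage}
\end{center}

There are 81 pairs of gaps, so two keys cannot be located in six
comparisons. Yet seven is \(3.5\) per key, while counting asks only for
\(\lg 9\approx3.17\). Here and below \(\lg=\log_2\). Can a large batch of
keys in a long list lose almost nothing per key?

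The same rounding accumulates in sorting. Let \(S(n)\) be the least number
of comparisons that sorts \(n\) distinct keys in the worst case. Counting
the possible orders gives
\[
 S(n)\ \ge\ \lg n!=n\lg n-(\lg e)\,n+O(\log n),\qquad \lg e\approx1.4427 .
\]
Binary insertion stays within \(n\) of this bound. The merge insertion of
Ford and Johnson \cite{FJ59} has an excess that oscillates between about
\(0.028n\) and \(0.114n\) \cite[\S5.3.1]{K98}. Manacher \cite{M79} showed
that merge insertion is not optimal, and Manacher, Bui and Mai \cite{MBM89}
improved it further. For the average number of comparisons, Iwama and
Teruyama \cite{IT20} obtained \(n\lg n-1.4106n+O(\log n)\); see also Stober
and Wei\ss{} \cite{SW20}. All these upper bounds leave a linear excess. To
our knowledge it has remained open whether the excess can be \(o(n)\), even
on average. Our first theorem shows that it can, in the worst case and for
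all \(n\).

\begin{theorem}[The cost of sorting]\label{thm:sort}
There is an absolute constant \(c>0\) such that
\[
 S(n)=\lg n!+O\bigl(n\,e^{-c\sqrt{\ln n}}\bigr).
\]
In particular \(S(n)=n\lg n-(\lg e)\,n+o(n)\).
\end{theorem}

The counting bound also holds on average, so the optimal average cost obeys
the same formula. Theorem~\ref{thm:sort} follows from an answer to our
question about batches.

\begin{theorem}[Locating many keys together]\label{thm:batch}
There is an absolute constant \(c>0\) with the following property. Given a
sorted list with \(G\ge2\) gaps and \(k\) further keys, a deterministic
strategy finds the gap of every key with at most
\[
 k\lg G+O\bigl(k\,e^{-c\sqrt{\ln G}}+G^4\bigr)
\]
comparisons.
\end{theorem}

Every strategy needs \(k\lg G\) comparisons, since there are \(G^k\)
possible answers. Searching for the keys separately needs
\(k\lceil\lg G\rceil\).

The closest earlier algorithms also pair keys. Merge insertion begins by
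doing so, Hwang and Lin \cite{HL71} found the optimal way to merge an ordered
pair into a list, and Iwama and Teruyama insert two keys at a time. Our
strategy interrupts these searches and gives the keys new partners many
times. In group testing, Chang and Hwang \cite{CH81} showed that two
searches can share tests so that only their total is rounded. Their tests
may use arbitrary subsets, which comparisons cannot do.

Our method has a parallel in Karpelevitch's work \cite{Kar26} on finding two
defectives with count tests. He describes a search by blocks of candidate
pairs. Each piece has one width, shared by all the answers in which it
occurs, and losses are measured as deficits of these widths. A nonnegative
combination of inequalities for the pieces then bounds the width at the
root. He uses such combinations to limit what any strategy can achieve. We
use one to show that our strategy cannot stall while the root is expensive.
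Our blocks come from staircases like Figure~\ref{fig:nine}, and the
combination is an integral. The widths themselves are set by queue lengths,
an idea from backpressure scheduling and flow algorithms \cite{TE92,AL93}.
The proofs use no theorem from these papers.

Section~\ref{sec:method} gives the strategy and the inequalities it
guarantees. Section~\ref{sec:round} combines them to remove a fixed fraction
of the rounding loss. Section~\ref{sec:sorting} repeats that step and proves
both theorems. All implied constants are absolute.

\section{How to price an unfinished search}\label{sec:method}
\subsection{Shelves and moves}
Call the \(G-1\) keys of the sorted list \emph{pivots}. Number the gaps
\(1,\ldots,G\), and write \(g(x)\) for the gap of a new key \(x\). We ask two
kinds of question. For any real \(t\), at most one comparison with a pivot
decides whether \(g(x)\le t\). A comparison between two new keys with
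answer \(x<y\) tells us that \(g(x)\le g(y)\).

A \emph{shelf} is a nonempty set \(T\) of consecutive gap numbers. A key may
be stored on \(T\) when its gap is known to lie in \(T\). We then forget
everything else about it. A key stored on a one-element shelf has been
located and leaves the search. Let \(n_T\) be the number of keys on \(T\),
so that \(n_T=0\) whenever \(|T|=1\). The \emph{potential} is
\[
 \Phi=\frac1G\sum_T\binom{n_T}{2}.
\]
Adding a key to \(T\) raises \(\Phi\) by \(n_T/G\). Removing one lowers it
by \((n_T-1)/G\).

A \emph{move} takes one or two keys from their shelves, compares them
adaptively with pivots and with each other, and stores them again. The move
is \emph{profitable} if, for every sequence of answers consistent with the
starting shelves, \(\Phi\) falls by more than the number of comparisons
made. A state is \emph{stable} if it has no profitable move.

The strategy is as follows.
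\begin{enumerate}
\item Store one new key on the full shelf \(\{1,\ldots,G\}\).
\item Make profitable moves until the state is stable. If any new keys
remain, return to step~1.
\item Locate the keys left on the shelves by separate binary searches.
\end{enumerate}
Step~2 ends because \(G\Phi\) is a nonnegative integer that decreases at
each move. The potential pays for every comparison in that step, and it
rises only in step~1. Our task is therefore to bound the number of keys on
the full shelf in a stable state.

\subsection{What a stable state certifies}
Fix a stable state. From now on an \emph{interval} is a real interval
\(J=(a,b]\subseteq(0,G]\), possibly empty, with length \(|J|=b-a\). Define
its \emph{width} \(w(J)\) by
\begin{equation}\label{eq:width}
 \lg w(J)=\frac1G\min\{n_T:\ T\text{ is a shelf and }T\supseteq J\cap\Z\}.
\end{equation}
Thus \(\lg w(J)\) is the cheapest price for storing a key whose gap lies in
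\(J\). Widths are at least one, and \(J\subseteq J'\) implies
\(w(J)\le w(J')\). They are step functions of the endpoints, so all the
integrals below exist. Step~1 raises the potential by exactly
\(\lg w((0,G])\). We shall prove that \(w((0,G])\) is at most about \(G\).

A \emph{plan} for two keys is a decision tree of comparisons. At each leaf
it names intervals \(I,I'\) that are known to contain their gaps. The
\emph{value} of the plan is the largest value of \(2^t\,w(I)\,w(I')\) over
its leaves, where \(t\) is the depth of the leaf. A comparison followed by
plans of value at most \(X\) gives a plan of value at most \(2X\).

\begin{lemma}\label{lem:stable}
Every stable state has the following properties.
\begin{enumerate}
\item[(a)] Let \(j\ge0\) be an integer. If \(|T|\le2^j\), then
\(n_T\le Gj+1\). If \(|J|\le2^j\), then \(w(J)\le2^{j+1/G}\).
\item[(b)] Suppose two keys with gaps in \(J\) and \(J'\) have a plan of
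value at most \(X\). If \(w(J)>2\) and \(w(J')>2\), then
\(w(J)\,w(J')\le2^{4/G}X\).
\end{enumerate}
\end{lemma}
\begin{proof}
Binary search locates a key from \(T\) in at most \(j\) comparisons and
lowers \(\Phi\) by \((n_T-1)/G\). This move is not profitable, so
\(n_T\le Gj+1\). An interval of length at most \(2^j\) contains at most
\(2^j\) integers. If it contains none, its width is one. This proves~(a).

For (b), the sets \(T=J\cap\Z\) and \(T'=J'\cap\Z\) are shelves, each
holding more than \(G\) keys. Take one key from \(T\) and a different key
from \(T'\). Even when \(T=T'\), this lowers \(\Phi\) by at least
\[
 (n_T+n_{T'}-3)/G\ \ge\ \lg\bigl(w(J)w(J')\bigr)-3/G .
\]
Follow the plan to a leaf, and store the keys on shelves attaining the
minimum in \eqref{eq:width} for \(I\) and \(I'\). This raises \(\Phi\) by at
most \(\lg(w(I)w(I'))+1/G\). The last term allows for the two shelves being
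equal. As the move is not profitable, some leaf has
\[
 \lg\bigl(w(J)w(J')\bigr)-4/G\ \le\ t+\lg\bigl(w(I)w(I')\bigr)\ \le\ \lg X .
 \qedhere
\]
\end{proof}

We record progress by bounds of the form
\[
 w(J)\le A\,(|J|+s)\quad\text{for every interval }J.
 \tag*{\(\mathrm B(A,s)\)}
\]
Part~(a) gives \(\mathrm B(3,1)\), and also \(w(J)\le3G\). We want to bring
\(A\) close to one while \(s\) stays much smaller than \(G\).

\subsection{Cutting a staircase into equal blocks}
Assume that \(G\) is sufficiently large, and set
\[
 \eps=e^{-\sqrt{\ln G}} .
\]
Then \(1/G\le\eps\) and \(\ln(3G)\le1/\eps\). Fix a power of two \(m\) with
\(\eps^{-2}\le m<2\eps^{-2}\).

Suppose that a key \(v\) has its gap in \((a,b]\), and that narrowing it
down also confines a second key \(u\). We say that the keys form a
\emph{staircase} with \emph{rows} \(J(z)\), \(a\le z\le b\), in either of
two cases:
\begin{itemize}
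\item the intervals \(J(z)\) grow with \(z\), and \(g(v)\le z\) implies
\(g(u)\in J(z)\);
\item the intervals \(J(z)\) shrink with \(z\), and \(g(v)>z\) implies
\(g(u)\in J(z)\).
\end{itemize}
In Figure~\ref{fig:nine} we gave the wide rows a shorter search. Here we
give them thinner blocks, so that every block has nearly the same cost.

\begin{lemma}\label{lem:stair}
Assume \(\mathrm B(A,s)\). For a staircase with \(a<b\), put
\(f(z)=w(J(z))\) and \(F=\max f\). There is a plan of value at most
\[
 A\left(\frac1{1-\eps}\int_a^b f(z)\,dz+msF\right).
\]
\end{lemma}
\begin{proof}
Suppose the rows grow, so that \(f\) is nondecreasing. Define
\[
 \lambda=\frac1{(1-\eps)m}\int_a^b f,\qquad z_0=b,\qquad
 z_{i+1}=\max\{a,\ z_i-\lambda/f(z_i)\}.
\]
We claim that \(z_m=a\). Otherwise all \(m\) steps have full length, and
\[
 \int_{z_{i+1}}^{z_i}f\ \ge\ \lambda\,\frac{f(z_{i+1})}{f(z_i)}
 \ \ge\ \lambda\left(1+\ln\frac{f(z_{i+1})}{f(z_i)}\right)
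 \qquad(0\le i<m).
\]
The logarithms telescope. Since \(1\le f\le3G\) and
\(\ln(3G)\le\eps m\), their sum is at least \(-\eps m\). Hence
\(\int_{z_m}^b f\ge\lambda(1-\eps)m=\int_a^b f\). This is impossible when
\(z_m>a\).

Use at most \(\lg m\) comparisons to find the piece \((z_{i+1},z_i]\) that
contains \(g(v)\). Then \(g(u)\in J(z_i)\). At this leaf
\[
 2^t\,w((z_{i+1},z_i])\,w(J(z_i))
 \le mA\left(\frac{\lambda}{f(z_i)}+s\right)f(z_i)\le A(m\lambda+msF).
\]
If the rows shrink, start at \(z_0=a\) and put
\(z_{i+1}=\min\{b,z_i+\lambda/f(z_i)\}\). The same calculation applies to
the pieces \((z_i,z_{i+1}]\).
\end{proof}

\section{Where the rounding loss goes}\label{sec:round}
Lemma~\ref{lem:stable}(a) already gives nearly the right width to an
interval whose length is a power of two. The next lemma passes a fixed
fraction of that advantage to every long interval. Put \(\gamma=1/40000\).

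\begin{lemma}[One round]\label{lem:round}
There is an absolute constant \(C>0\) such that the following holds for all
sufficiently large \(G\). If a stable state satisfies \(\mathrm B(A,s)\)
with \(1\le A\le3\) and \(s\ge1\), then it satisfies
\(\mathrm B(A',s\eps^{-4})\), where
\[
 A'=A-\gamma(A-1)+C\eps .
\]
\end{lemma}

The proof occupies this section. An interval shorter than \(s\eps^{-3}\) has
width at most \(6s\eps^{-3}\le s\eps^{-4}\), which suffices because
\(A'\ge1\). So fix an interval \(J_0\) of length \(\ell\ge s\eps^{-3}\). We
must show that \(w(J_0)\le A'\ell\).

\subsection{Deficits}
Choose coordinates in which \(J_0\) is \((0,1]\). In the rest of this
section all intervals lie in \(J_0\), and positions, gap numbers and lengths
are given in these coordinates. Define the \emph{scaled width} and the
\emph{deficit} by
\[
 \omega(J)=\frac{w(J)}{A\ell},\qquad d(J)=|J|+\eps^3-\omega(J).
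\]
Then \(\mathrm B(A,s)\) gives \(0\le d(J)\le2\) and \(\omega(J)\le2\). Write
\(d(a,b)\) for \(d((a,b])\). The \emph{scaled value} of a plan is its value
divided by \((A\ell)^2\).

For a staircase inside \(J_0\) we have \(F\le2A\ell\), and so
\(msF\le4\eps A\ell^2\). Lemma~\ref{lem:stair} therefore gives a plan of
scaled value at most
\begin{equation}\label{eq:stair}
 \int_a^b\omega(J(z))\,dz+O(\eps).
\end{equation}

Next, a plan of scaled value at most \(X\) for keys in \(J\) and \(J'\)
implies
\begin{equation}\label{eq:plan}
 |J'|\,d(J)+|J|\,d(J')\ \ge\ |J|\,|J'|-X-O(\eps).
\end{equation}
This is trivial for \(X\ge1\), so let \(X<1\). We first have
\(\omega(J)\omega(J')\le X+O(\eps)\). If both unscaled widths exceed two,
this is Lemma~\ref{lem:stable}(b). Otherwise one scaled width is at most
\(2/\ell\le2\eps^3\), and the product is \(O(\eps)\). On the other hand,
expanding the product and dropping the term \(d(J)d(J')\ge0\) gives
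\[
 \omega(J)\omega(J')\ge|J|\,|J'|-|J'|\,d(J)-|J|\,d(J')-O(\eps).
\]
Together these prove \eqref{eq:plan}.

\subsection{Two keys in the same interval pass deficits upward}
Take two keys with gaps in a nonempty interval \((a,b]\), and compare them.
With the larger key as \(v\), they form a staircase with rows \((a,z]\).
Counting the first comparison, \eqref{eq:stair} gives scaled value at most
\[
 2\int_a^b\omega((a,z])\,dz+O(\eps)
 =(b-a)^2-2\int_a^b d(a,z)\,dz+O(\eps).
\]
We could instead take the smaller key as \(v\), with rows \((z,b]\).
Substituting these two plans into \eqref{eq:plan} gives
\begin{align}
 \int_a^b d(a,z)\,dz&\le(b-a)\,d(a,b)+O(\eps),\label{eq:left}\\
 \int_a^b d(z,b)\,dz&\le(b-a)\,d(a,b)+O(\eps).\label{eq:right}
\end{align}

Let \(\Delta\) be the total deficit of the subintervals of \(J_0\),
\[
 \Delta=\int_0^1\!\int_0^b d(a,b)\,da\,db .
\]
Apply \eqref{eq:right} to each \((0,b]\), use \(b\le1\) and \(d\ge0\), and
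then apply \eqref{eq:left} to \((0,1]\). We obtain
\begin{equation}\label{eq:total}
 \Delta\ \le\ \int_0^1 b\,d(0,b)\,db+O(\eps)\ \le\ d(0,1)+O(\eps).
\end{equation}
It remains to find enough deficit among the subintervals. Those whose
lengths are close to a power of two are too few to give a fixed fraction of
\(A-1\). A second kind of plan supplies more.

\subsection{Two keys with the same centre create a deficit}
Suppose the interval of a key \(x\) is three units long, where the unit is a
power of two. Binary search pays for four. Give \(x\) a partner \(y\) whose
interval has the same centre and is four units long. Comparing \(x\) with
\(y\) halves the area of candidate pairs. Now cut the interval of \(x\) into
two units and one. This halves the area again, because the smaller piece
leaves more room for \(y\). Figure~\ref{fig:centre} shows the result. On
the dark block, \(x\) has an interval of exactly one unit and can finish
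without rounding. Other lengths for \(x\) need other lengths for \(y\).

\begin{center}
\begin{minipage}{.92\linewidth}\centering
\begin{tikzpicture}[x=1.35cm,y=.95cm,font=\small]
\fill[black!10] (-1.5,-2)--(1.5,-2)--(1.5,1.5)--(-1.5,-1.5)--cycle;
\fill[black!32] (.5,-2) rectangle (1.5,.5);
\draw (-1.5,-2) rectangle (1.5,2);
\draw (-1.5,-1.5)--(1.5,1.5);
\draw[thick] (.5,-2)--(.5,.5);
\draw[dashed] (.5,.5)--(1.5,.5);
\node at (-.55,1) {\(x<y\)};
\node at (-.25,-1.35) {\(y<x\)};
\node[below] at (-1.5,-2) {\(-h\)};
\node[below] at (.5,-2.07) {\(\tau\)};
\node[below] at (1.5,-2) {\(h\)};
\node[left] at (-1.5,-1.85) {\(-H\)};
\node[left] at (-1.5,2) {\(H\)};
\node[right] at (1.5,.5) {\(\tau\)};
\end{tikzpicture}
\captionof{figure}{Candidate pairs for \(h=3/2\), \(H=2\) and \(\tau=1/2\),
with \(g(x)\) horizontal. The shaded regions on the two sides of the heavy
line both have area three.}\label{fig:centre}
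\end{minipage}
\end{center}

Choose \(D\in(1/16,1/8]\) so that \(D\ell\) is a power of two, and put
\(\beta=1-1/A\in[0,2/3]\). By Lemma~\ref{lem:stable}(a),
\begin{equation}\label{eq:dyadic}
 \omega(I)\le(1-\beta)D+O(\eps)\qquad\text{whenever }|I|=D .
\end{equation}
For \(\zeta\in[3/8,5/8]\) and \(\tau\in[1/4,1/2]\), set
\[
 h=1+\tau,\qquad H=1+\frac1{2\tau}-\frac\beta2,
\]
\[
 J=(\zeta-hD,\ \zeta+hD],\qquad J'=(\zeta-HD,\ \zeta+HD].
\]
We have \(h\le3/2<5/3\le H\le3\), so \(J\subseteq J'\subseteq(0,1]\). The
term \(-\beta/2\) tilts the second comparison slightly. It will let both
answers share the saving on the dark block. We shall use the identity
\begin{equation}\label{eq:hH}
 hH=H+\tau+\tfrac12-\tfrac12\tau\beta .
\end{equation}

We describe a plan for keys \(x,y\) with gaps in \(J,J'\). In this
description, measure positions from \(\zeta\) in units of \(D\). Thus
\(g(x)\in(-h,h]\) and \(g(y)\in(-H,H]\). Compare the keys, and suppose first
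that \(y<x\). Ask whether \(g(x)\le\tau\).

If so, the keys form a staircase with \(v=x\) in \((-h,\tau]\) and rows
\((-H,z]\). Bound each scaled width by the length of the row plus
\(\eps^3\). By \eqref{eq:stair} and \eqref{eq:hH}, there is a continuation
of scaled value at most \(D^2X_1+O(\eps)\), where
\[
 X_1=\int_{-h}^{\tau}(z+H)\,dz=(1+2\tau)\bigl(H-\tfrac12\bigr)
    =hH-\tfrac12\tau\beta\ \le\ hH-\tfrac18\beta .
\]

If not, take \(v=y\), whose gap lies in \((-H,h]\). The rows for \(x\) are
\((\max\{z,\tau\},h]\). For \(z\le\tau\) the row is one unit long, so
\eqref{eq:dyadic} applies to it. The other rows form a triangle of area
\(1/2\). The scaled value is at most \(D^2X_2+O(\eps)\), where
\[
 X_2=(1-\beta)(H+\tau)+\tfrac12
    =hH-\beta\bigl(H+\tfrac12\tau\bigr)\ \le\ hH-\tfrac18\beta .
\]

When \(x<y\), ask whether \(g(x)\le-\tau\). If not, use \(v=x\) in
\((-\tau,h]\) with rows \((z,H]\). If so, use \(v=y\) in \((-h,H]\) with
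rows \((-h,\min\{z,-\tau\}]\). These staircases are reflections of the
previous two and give the same \(X_1,X_2\).

Two comparisons precede each staircase. The whole plan therefore has scaled
value at most
\[
 4D^2\bigl(hH-\tfrac18\beta\bigr)+O(\eps)
 =|J|\,|J'|-\tfrac12\beta D^2+O(\eps).
\]
Apply \eqref{eq:plan}. Since \(|J|,|J'|\le6D\) and deficits are
nonnegative, we get
\begin{equation}\label{eq:pair}
 d(J)+d(J')\ \ge\ \frac{\beta D}{12}-O(\eps).
\end{equation}

\subsection{Adding the inequalities}
Inequality \eqref{eq:pair} does not say which of the two intervals carries
the deficit. We do not need to know. An interval has the same width in
every plan, and both intervals are counted in \(\Delta\).

Integrate \eqref{eq:pair} over the square of parameters \((\zeta,\tau)\),
which has area \(1/16\). The map from \((\zeta,\tau)\) to the endpoints of
\(J\) is injective, with Jacobian \(2D\). The map to the endpoints of \(J'\)
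is also injective. Its Jacobian has absolute value \(D/\tau^2\ge4D\). As
\(d\ge0\), changing variables gives
\[
 \left(\frac1{2D}+\frac1{4D}\right)\Delta\ \ge\ \frac{\beta D}{192}-O(\eps).
\]
Now \(D>1/16\), so
\[
 \Delta\ \ge\ \frac{\beta D^2}{144}-O(\eps)\ \ge\ \gamma\beta-O(\eps).
\]
By \eqref{eq:total} the same lower bound holds for \(d(0,1)\). Hence
\(\omega(J_0)\le1-\gamma\beta+O(\eps)\). Multiply by \(A\ell\), and use
\(A\beta=A-1\) and \(A\le3\), to obtain
\[
 w(J_0)\le\bigl(A-\gamma(A-1)+O(\eps)\bigr)\ell .
\]
This proves Lemma~\ref{lem:round}.\qed

\section{How many comparisons does sorting need?}\label{sec:sorting}
\subsection{The cost of a batch}
\begin{proof}[Proof of Theorem~\ref{thm:batch}]
For bounded \(G\), separate binary searches suffice. Let \(G\) be large
enough for Lemma~\ref{lem:round} and for \(C\eps\le2\gamma\). Consider any
stable state. Start from \(\mathrm B(3,1)\) and apply the lemma repeatedly.
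After \(j\) rounds we have \(\mathrm B(A_j,\eps^{-4j})\), where
\[
 A_0=3,\qquad A_{j+1}-1=(1-\gamma)(A_j-1)+C\eps .
\]
Every \(A_j\) lies in \([1,3]\), and
\(A_j-1\le2e^{-\gamma j}+C\eps/\gamma\). Take
\(j=\lfloor\sqrt{\ln G}/8\rfloor\). Then \(\eps^{-4j}\le\sqrt G\), so
\[
 \lg w((0,G])\le\lg\bigl(A_j(G+\sqrt G)\bigr)
 =\lg G+O\bigl(e^{-c_0\sqrt{\ln G}}\bigr),\qquad c_0=\gamma/8 .
\]

Each new key enters a stable state, and so raises \(\Phi\) by at most this
amount. The potential starts at zero and never becomes negative. All the
moves together therefore use at most
\(k\lg G+O(ke^{-c_0\sqrt{\ln G}})\) comparisons, whatever the answers are.

At the end the state is stable. There are at most \(G^2\) shelves, each
holding at most \(G\lceil\lg G\rceil+1\) keys by Lemma~\ref{lem:stable}(a).
The final binary searches take \(O(G^3\log^2G)=O(G^4)\) comparisons.
\end{proof}

\subsection{From batches to a sorted list}
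Theorem~\ref{thm:batch} needs many more keys than gaps. We apply it to a
sparse set of pivots, spaced so that the remaining search for each key has
almost no rounding loss.

\begin{proof}[Proof of Theorem~\ref{thm:sort}]
The lower bound is the counting bound. For the upper bound let \(n\) be
large. Sort the first \(N_0=\lceil\sqrt n\rceil\) keys by binary insertion,
using at most \(\lg N_0!+N_0\) comparisons.

Suppose that \(N\) keys are sorted, with \(N_0\le N<n\). Put
\(K=\lfloor N^{3/4}\rfloor\) and take a batch of \(k=\min\{K,n-N\}\) new
keys. Choose a power of two \(P\) with \(N^{7/8}\le P<2N^{7/8}\). Use every
\((P-K)\)-th key of the sorted list as a pivot. The pivots divide its
\(N+1\) gaps into
\[
 G=\left\lceil\frac{N+1}{P-K}\right\rceil=\Theta(N^{1/8})
\]
cells of at most \(P-K\) gaps each. Find the cell of every new key by
Theorem~\ref{thm:batch}. Then insert the keys into their cells one at a
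time by binary search. Even if the whole batch falls into one cell, that
cell never has more than \(P\) gaps. Each insertion takes at most \(\lg P\)
comparisons.

We have
\[
 GP\le(N+1)\frac{P}{P-K}+P=(N+1)\bigl(1+O(N^{-1/8})\bigr).
\]
Also \(G^4=O(\sqrt N)\), and \(\ln G\ge(\ln n)/25\) for large \(n\). With
\(c=c_0/5\), the batch costs at most
\[
 k\lg(N+1)+O\bigl(k\,e^{-c\sqrt{\ln n}}+\sqrt N\bigr).
\]
The first term is at most \(\lg\bigl((N+k)!/N!\bigr)\). For every batch but
the last, \(\sqrt N=O(kn^{-1/8})\). The last contributes \(O(\sqrt n)\).
Summing over the batches and adding the initial sort gives
\[
 S(n)\le\lg n!+O\bigl(n\,e^{-c\sqrt{\ln n}}\bigr).\qedhere
\]
\end{proof}

The strategy also runs in polynomial time. During a move, our knowledge
consists of at most two shelves and the result of the comparison between
the keys, if it has been made. There are \(O(G^4)\) such positions, and
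every useful comparison refines the position. For each choice of starting
shelves, backward induction therefore finds a profitable move if one
exists. Each move lowers \(G\Phi\) by at least one, so a batch has
\(O(kG\log G)\) moves.

\subsection{What remains open}
Theorem~\ref{thm:sort} settles the linear term of \(S(n)\), but does not
determine the order of \(S(n)-\lg n!\). The square root in our bound has a
simple cause. Each round reduces the loss by a constant factor and
multiplies the shortest useful length by a power of \(1/\eps\). Reaching a
loss of \(\eps\) takes about \(\ln(1/\eps)\) rounds, so \(\ln G\) must be of
order \(\ln^2(1/\eps)\). Can a round be made to cost only a constant factor
in length? That would give \(S(n)=\lg n!+O(n^{1-\delta})\) for some
\(\delta>0\).

Our constant \(c\) is very small, and the proof improves no bound at
practical sizes. It would be interesting to know how early a strategy that
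changes partners can overtake merge insertion.

\paragraph{Computation.} No step of the proofs relies on a computer
calculation.

\paragraph{Use of generative AI.} The arguments and text were produced by
Claude, an AI model made by Anthropic.

\end{document}
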